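# Duality of metric entropy up to logarithmic factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pietsch's duality conjecture for entropy numbers was disproved in 2026. We show that it holds up to logarithmic factors, with no dependence on the dimension or on the spaces. For every operator between Banach spaces,
$$e_{Cn\log n}(T^*)\le C\log n\; e_n(T),$$
and the same holds with $T$ and $T^*$ exchanged. In particular, the entropy numbers of an operator and of its adjoint always have the same polynomial order of decay. If only a large fixed factor $a$ may be lost in the radius, the index $n$ must be replaced by $n^{1+\gamma(a)+o(1)}$, where $e^{-Ca}\le\gamma(a)\le C/a$. The proof compares packing with convexified packing through a Pascal-triangle recursion for mutual information.

## 1. Introduction

The entropy number $e_n(T)$ of a bounded operator $T$ is the infimum of those $\varepsilon$ for which the image of the unit ball is covered by $2^{n-1}$ balls of radius $\varepsilon$. Non-integer indices are rounded up. For origin-symmetric convex bodies $K,L\subset\mathbb R^d$, let $N(K,L)$ be the least number of translates of $L$ that cover $K$. Logarithms are natural, and $C,c$ denote positive absolute constants.

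Schauder's theorem says that $T$ is compact if and only if $T^*$ is. In 1972 Pietsch [Pie] asked for a quantitative version: are there absolute constants $a,b$ such that
$$e_{bn}(T^*)\le a\,e_n(T)\quad\text{for all }T\text{ and }n?\tag{1}$$
Such an inequality lets one estimate whichever of the two operators is easier. For example, Lifshits [Li] bounds the entropy of critical summation and Volterra operators through their adjoints, which is possible because one of his spaces is a Hilbert space.

### Previous results

* König and Milman [KM] proved $N(L^\circ,K^\circ)\le C^dN(K,L)$. This gives duality when the entropy is at least proportional to the dimension.
* Artstein, Milman and Szarek [AMS] proved (1) when one space is a Hilbert space. With Tomczak-Jaegermann [AMST], and building on Bourgain, Pajor, Szarek and Tomczak-Jaegermann [BPST], they extended this to K-convex spaces, with constants depending on the space.
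* For arbitrary bodies, the best estimate I know is due to E. Milman [Mi]:
$$\log N(K,L)\le C\log(1+d)\log\log(2+d)\;\log N\Big(L^\circ,\frac{K^\circ}{C\log(1+d)}\Big).\tag{2}$$
Its losses depend on the dimension $d$.
* A 2026 preprint of OpenAI [OAI] shows that (1) is false for every pair $a,b$.

It remains to ask how far apart the entropy numbers of $T$ and $T^*$ can be, and in particular whether they can decay at different polynomial rates. We show that the rates are always the same.

### New results

**Theorem 1.** Let $a,b,n$ be positive integers with $\binom{a+b}{a}\ge n$. For every bounded operator $T$ between real or complex Banach spaces,
$$e_{Cbn}(T^*)\le Ca\,e_n(T)\qquad\text{and}\qquad e_{Cbn}(T)\le Ca\,e_n(T^*).$$
Likewise, in every dimension, $N(K,L)\le 2^n$ implies $N(L^\circ,CaK^\circ)\le 2^{Cbn}$.

**Corollary 2.** The following statements hold for every $T$, and also with $T$ and $T^*$ exchanged.

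1. For $n\ge2$, $\ e_{Cn\log n}(T^*)\le C\log n\;e_n(T)$.
2. For all positive integers $k,n$,
$$e_{Ckn^{1+1/k}}(T^*)\le Ck\,e_n(T),\qquad e_{Ckn}(T^*)\le Ck\,n^{1/k}e_n(T).$$
3. If $\alpha>0$ and $e_n(T)=O(n^{-\alpha})$, then $e_n(T^*)=O(n^{-\alpha}(\log n)^{1+\alpha})$.
4. The sequences $\dfrac{\log(1/e_n(T))}{\log n}$ and $\dfrac{\log(1/e_n(T^*))}{\log n}$ have the same lower limit and the same upper limit.

Thus the dimension in (2) can be replaced by the entropy itself. Together with [KM], this also removes the factor $\log\log(2+d)$ from (2).

The power loss in the first inequality of part 2 cannot be avoided.

**Theorem 3.** Let $a,b,n$ be positive integers with $n\ge(2b)^{\exp(Ca)}$. There is an operator $T$ from a finite-dimensional $\ell_1$ space to a finite-dimensional $\ell_\infty$ space such that $e_{bn}(T^*)>a\,e_n(T)$.

Let $\gamma(a)$ be the infimum of the $\gamma\ge 0$ such that, for all sufficiently large $n$, every $T$ satisfies $e_{n^{1+\gamma}}(T^*)\le a\,e_n(T)$. Corollary 2 and Theorem 3 give
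$$e^{-Ca}\le\gamma(a)\le C/a\qquad(a\ge C).\tag{3}$$
Theorem 3 also shows that the radius factor $\log n$ in part 1 cannot be replaced by $o(\log\log n)$. Its proof uses the construction of [OAI], with a more economical encoding that produces a power gap.

Theorem 1 comes from a result about arbitrary sets, which need not be convex. A set is *$t$-separated* if its pairwise distances exceed $t$. Following [BPST, AMST], a sequence $x_1,\dots,x_M$ is *convexly $t$-separated* if
$$\operatorname{dist}\big(x_j,\operatorname{conv}\{x_i:i<j\}\big)>t\qquad(2\le j\le M).$$

**Theorem 4.** (i) Let $X$ be a nonempty subset of a real seminormed space, with diameter at most a positive integer $R$. Suppose that convexly $1$-separated sequences in $X$ have length at most an integer $M$, and put $H=\log(2RM)$. If $a,b$ are positive integers with
$$\binom{a+b}{a}\ge R^2H,$$
then every $20a$-separated subset of $X$ has at most $4e^{2bH}$ elements.

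(ii) Let $\beta(\varepsilon)$ be the supremum of the $\beta$ with the following property. For all large $N$, any $N$ points in any normed space, with pairwise distances in $[1,2]$, contain a convexly $\varepsilon$-separated sequence of length at least $\exp((\log N)^\beta)$. Then
$$1-20\varepsilon\le\beta(\varepsilon)\le1-\varepsilon/3\qquad(0<\varepsilon<1/20).$$

The method also gives polynomial dependence on the K-convexity constant, that is, on the norm of the Rademacher projection.

**Theorem 5.** Let $\kappa$ be the smaller of the K-convexity constants of the spaces with unit balls $K$ and $L$. Then
$$\log N(K,L)\le C\kappa^2\log(2\kappa)\,\log N\big(L^\circ,(C\kappa^2)^{-1}K^\circ\big).$$

Three questions are not settled here: the true order of $\gamma(a)$ in (3), whether any logarithm is needed in part 3 of Corollary 2, and E. Milman's conjecture [Mi] that both losses in Theorem 5 can be taken to be $C\kappa$.

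## 2. Separation and convex separation

This section proves Theorem 4(i). Fix $X,R,M,H$ as in its statement. All random variables take finitely many values, and $I(\cdot\,;\cdot\mid\cdot)$ denotes conditional mutual information.

### 2.1. A stationary coupling

Every measure on $X$ has a self-coupling that carries little information but nearly preserves position on average.

**Lemma 6.** For every finitely supported probability measure $\mu$ on $X$, there are random variables $y,y'$, both with law $\mu$, such that
$$I(y;y')\le H,\qquad \mathbb E\big\|y-\mathbb E[y'\mid y]\big\|\le2 .$$

*Proof.* Put $N=RM$. Given $x_1,\dots,x_N\in X$, with repetitions allowed, call a nonnegative $N\times N$ matrix $A$ *feasible* if:

* its diagonal is zero;
* for each $i$, its $i$th row and $i$th column have the same sum $\alpha_i\le1$;
* for each $i$, $\ \big\|\sum_jA_{ij}(x_j-x_i)\big\|\le\alpha_i$.

We claim that some feasible matrix has $\sum_i\alpha_i=N-M$. The feasible matrices form a nonempty compact set. Choose one maximizing $\sum_i\alpha_i$, and let $J=\{i:\alpha_i<1\}$.

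Suppose $|J|>M$. Then there is a nonempty $J'\subset J$ such that each $x_i$ with $i\in J'$ is within distance $1$ of $\operatorname{conv}\{x_j:j\in J'\setminus\{i\}\}$. Otherwise we could remove the indices of $J$ one at a time, each time removing a point at distance more than $1$ from the hull of those remaining. The reverse order would be a convexly $1$-separated sequence of length $|J|$.

Hence there is a stochastic matrix $Q$ on $J'$, with zero diagonal, such that $\|\sum_jQ_{ij}(x_j-x_i)\|\le1$ for each $i\in J'$. Let $(p_i)$ be a stationary distribution of $Q$. The matrix $(p_iQ_{ij})$ has $i$th row sum and $i$th column sum equal to $p_i$. Adding a small positive multiple of it to $A$ preserves feasibility and increases $\sum_i\alpha_i$, a contradiction.

So $|J|\le M$ and $\sum_i\alpha_i\ge N-M$. Scaling down proves the claim.

Now let $x_1,\dots,x_N$ be independent with law $\mu$, and choose such a matrix $A$ for each outcome. Define
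$$\pi_0(u,v)=\frac1N\,\mathbb E\sum_{i\ne j}A_{ij}\mathbf 1\{x_i=u,\ x_j=v\}.$$
The two marginals of $\pi_0$ equal the same measure $\mu_0\le\mu$, of mass $1-1/R$. Since $A_{ij}\le1$, independence gives $\pi_0\le(N-1)\,\mu\otimes\mu$.

Let $(y,y')$ have law
$$\pi=\pi_0+R\,(\mu-\mu_0)\otimes(\mu-\mu_0).$$
Both marginals are $\mu$. Also $\pi\le(N-1+R)\,\mu\otimes\mu\le e^H\mu\otimes\mu$, so $I(y;y')\le H$. Finally,
$$\mathbb E\big\|y-\mathbb E[y'\mid y]\big\|=\sum_u\Big\|\sum_v\pi(u,v)(v-u)\Big\|.$$
By feasibility, $\pi_0$ contributes at most $1$. The rest of $\pi$ has mass $1/R$ and the diameter is at most $R$, so it also contributes at most $1$. ∎

### 2.2. The Pascal recursion

The next proposition is the main step. The coupling of Lemma 6 can be used in two ways. We can reveal the coupled point, which costs $H$ in information, or move to it, which costs $2$ in accuracy. The chain rule splits the remaining information between these two options. Conditioning to reduce mutual information is familiar from correlation rounding; see, for example, [RT].

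**Proposition 7.** Let $x$ be a random point of a finite set $S\subset X$, and let $a,b\ge0$ be integers. There are a random variable $s$ and an $S$-valued random variable $w$, jointly distributed with $x$, such that
$$I(x;s)\le bH,\qquad \mathbb E\big\|x-\mathbb E[w\mid x,s]\big\|\le2a+2,\qquad I(x;w\mid s)\le\frac{2H}{\binom{a+b}{a}}.$$

*Proof.* Let $s_0$ be constant. Given $s_k$, apply Lemma 6 to the conditional law of $x$. Choose $z_{k+1}$ so that, conditionally on $s_k$, the pair $(z_{k+1},x)$ has the law of $(y,y')$. Note that $x$ is the *second* coordinate. Put $s_{k+1}=(s_k,z_{k+1})$. Then
$$(z_{k+1},s_k)\overset{d}{=}(x,s_k),\qquad \mathbb E\big\|z_{k+1}-\mathbb E[x\mid z_{k+1},s_k]\big\|\le2.\tag{4}$$
Also $I(x;z_{k+1}\mid s_k)\le H$, so $I(x;s_k)\le kH$.

Call an $S$-valued variable $w$, jointly distributed with $(x,s_k)$, *$(k,j)$-admissible* if
$$\mathbb E\big\|x-\mathbb E[w\mid x,s_k]\big\|\le2j+2.$$
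Let $\rho(k,j)$ be the infimum of $I(x;w\mid s_k)$ over all such $w$. It depends only on $j$ and the law of $(x,s_k)$, and it is finite because $w=x$ is admissible. Lemma 6 gives $\rho(0,0)\le H$. We claim that
$$\rho(k,j)\ \ge\ \rho(k,j+1)+\rho(k+1,j).\tag{5}$$

Write $s=s_k$ and $z=z_{k+1}$. Let $w$ be $(k,j)$-admissible, and realize it so that $w$ and $z$ are conditionally independent given $(x,s)$. The chain rule gives
$$I(x;w\mid s)=I(x,z;w\mid s)=I(z;w\mid s)+I(x;w\mid s,z).\tag{6}$$

Since $\mathbb E[w\mid x,s,z]=\mathbb E[w\mid x,s]$, the variable $w$ is $(k+1,j)$-admissible. So the last term of (6) is at least $\rho(k+1,j)$.

The same conditional independence gives
$$z-\mathbb E[w\mid z,s]=\big(z-\mathbb E[x\mid z,s]\big)+\mathbb E\big[\,x-\mathbb E[w\mid x,s]\ \big|\ z,s\,\big].$$
By (4) and Jensen's inequality, the expected norm of this vector is at most $2+(2j+2)$. The pair $(z,s)$ has the same law as $(x,s)$. Hence the triple $(z,s,w)$ competes in the infimum defining $\rho(k,j+1)$, with $z$ in the role of $x$. Thus $I(z;w\mid s)\ge\rho(k,j+1)$, and (5) follows.

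Iterating (5) gives
$$H\ \ge\ \rho(0,0)\ \ge\sum_{k+j=a+b}\binom{a+b}{k}\rho(k,j)\ \ge\ \binom{a+b}{a}\rho(b,a).$$
Take $s=s_b$ and a $(b,a)$-admissible $w$ close enough to the infimum. ∎

### 2.3. Proof of Theorem 4(i)

We use Fano's inequality in the following form. If $x$ is uniform on a finite $4t$-separated set $S$, and a function $\hat x$ satisfies $\mathbb E\|x-\hat x(s)\|\le t$, then
$$|S|\le4e^{2I(x;s)}.\tag{7}$$
Indeed, with probability at least $1/2$, the point $x$ is the unique point of $S$ within $2t$ of $\hat x(s)$. Fano's inequality then gives $\log|S|-I(x;s)\le\log2+\frac12\log|S|$.

Let $S\subset X$ be finite and $20a$-separated, and let $x$ be uniform on $S$. Take $s,w$ from Proposition 7, so that $I(x;w\mid s)\le2/R^2$.

The barycentres of two probability measures on $S$ differ by at most $R$ times their total variation distance. By the inequalities of Pinsker and Jensen,
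$$\mathbb E\big\|\mathbb E[w\mid x,s]-\mathbb E[w\mid s]\big\|\le R\sqrt{I(x;w\mid s)/2}\le1.$$
Therefore $\mathbb E\|x-\mathbb E[w\mid s]\|\le2a+3\le5a$. Now (7) gives $|S|\le4e^{2bH}$. ∎

## 3. Duality

We work in a setting that covers both directions of Theorem 1. Let $F$ and $B$ be nonempty symmetric convex sets in two real vector spaces. Let $\langle f,x\rangle$ be a bilinear form that is bounded on $F\times B$. On the span of $B$, put
$$\|x\|=\sup_{f\in F}|\langle f,x\rangle|.$$
Assume the following.

$(*)$ There is $G\subset F$ with $|G|\le2^n$ such that each $f\in F$ has some $g\in G$ with $\sup_{x\in B}|\langle f-g,x\rangle|\le1$.

We first reduce to sets whose diameter is polynomial in $n$, using the classical device of a nearly maximal determinant.

**Lemma 8.** Under $(*)$, the set $B$ is a union of at most $6^n$ sets of diameter at most $72n^2$.

*Proof.* Let $\Delta_0=1$. For $k\ge1$, let $\Delta_k$ be the supremum of $|\det A|$ over the matrices $A=(\langle f_i,x_j\rangle)_{i,j\le k}$ with $f_i\in F$ and $x_j\in B$. The absolutely convex hull of the rows of such a matrix has volume $2^k|\det A|/k!$. By $(*)$, it is covered by $2^n$ cubes of side $2$. Hence
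$$\Delta_k\le k!\,2^n.\tag{8}$$

Put $\Lambda=4(n+1)$ and $\Theta=\max_{0\le k\le n+1}\Delta_k/\Lambda^k\ge1$. By (8), the term with $k=n+1$ is less than $1/2$. So we can choose $k\le n$ and a $k\times k$ matrix $A$ as above with $|\det A|\ge\Theta\Lambda^k/2$. Then
$$\Delta_k\le2|\det A|,\qquad\Delta_{k+1}\le2\Lambda|\det A|.$$
If $k=0$, the diameter of $B$ is at most $4\Lambda\le 32n$, and we are done.

Otherwise define the row vector $\xi(f)=(\langle f,x_j\rangle)_j$ and the column vector $\eta(x)=(\langle f_i,x\rangle)_i$. Let $f\in F$ and $x\in B$. By Cramer's rule, all entries of $\xi(f)A^{-1}$ and $A^{-1}\eta(x)$ have absolute value at most $2$. Bordering $A$ by $f$ and $x$ and taking the Schur complement gives
$$|\langle f,x\rangle-\xi(f)A^{-1}\eta(x)|\le2\Lambda.$$
Consequently $\eta(B)\subset A[-2,2]^k$, and
$$\|x-y\|\le2k\|\eta(x)-\eta(y)\|_\infty+4\Lambda\qquad(x,y\in B).\tag{9}$$

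Take a maximal $2n$-separated subset of $\eta(B)$ in $\ell_\infty^k$. The cubes of radius $n$ around its points are disjoint and lie in the zonotope $A[-2,2]^k+[-n,n]^k$. By the volume formula for zonotopes and (8), the number of points is at most
$$\sum_{l=0}^k\Big(\frac2n\Big)^l\sum_{|I|=|J|=l}|\det A_{IJ}|\ \le\ 2^n\sum_{l=0}^k\Big(\frac2n\Big)^l\binom kl^2l!\ \le\ 2^n3^k\le6^n.$$
Here we used $\binom kl\,l!\le n^l$. By (9), preimages of these points form a net of $B$ of radius $4n^2+16(n+1)\le36n^2$. ∎

**Proof of Theorem 1.** Assume $(*)$ and $\binom{a+b}a\ge n$. We show that $B$ is covered by $2^{Cbn}$ balls of radius $Ca$.

Let $X$ be one of the sets given by Lemma 8. We bound the length of a convexly $3$-separated sequence $x_1,x_2,\dots$ in $X$ by a separation argument, as in [AMST]. By the minimax theorem, for each $j\ge2$ there is $f_j\in F$ such that
$$\langle f_j,x_j-x_i\rangle>3\quad\text{for all }i<j.$$
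Let $g_j\in G$ approximate $f_j$ as in $(*)$. Then $\langle g_j,x_j-x_i\rangle>1$ for all $i<j$.

Fix $g\in G$. Along the indices $j$ with $g_j=g$, the numbers $\langle g,x_j\rangle$ increase in steps larger than $1$. They lie in an interval of length $72n^2$. So the sequence has length at most
$$M=1+2^n(72n^2+1).$$

Apply Theorem 4(i) to $X$ with the seminorm $\|\cdot\|/3$ and $R=24n^2$. For an absolute constant $C_0$ we have $H\le C_0n$ and $R^2H\le C_0n^5$. Fix an integer $q\ge5$ with $2^{q-5}\ge C_0$. Since $\binom{a+b}a\ge\max(2,n)$,
$$\binom{qa+qb}{qa}\ge\binom{a+b}{a}^q\ge2^{q-5}n^5\ge R^2H.$$
So every subset of $X$ that is $60qa$-separated for $\|\cdot\|$ has at most $4e^{2qbC_0n}$ points. A maximal such subset is a net. Taking the union over the at most $6^n$ sets $X$ gives the required covering of $B$.

Now let $T:Z_1\to Z_2$ and $\varepsilon>e_n(T)$. Take for $F$ and $B$ the unit balls of $Z_1$ and $Z_2^*$, and put
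$$\langle f,x\rangle=\frac{\operatorname{Re}x(Tf)}{2\varepsilon}.$$
Then $(*)$ holds, where the factor $2$ allows the centres to be moved into $T(F)$. Also $\|x\|=\|T^*x\|/(2\varepsilon)$. This proves the first inequality. For the second, take $\varepsilon>e_n(T^*)$ and exchange $F$ and $B$. For convex bodies, take $F=K$, $B=L^\circ$ and half the usual scalar product. ∎

**Proof of Corollary 2.** For part 1, take $a=b=\lceil\log_2n\rceil$ and use $\binom{2a}a\ge2^a$. For part 2, let $a,b$ be $k$ and $\lceil kn^{1/k}\rceil$, in either order, and use $\binom{k+l}{k}\ge(l/k)^k$.

For large $m$, let $n(m)$ be the largest $n$ with $\lceil Cn\log n\rceil\le m$. Then $n(m)\asymp m/\log m$, and part 1 gives
$$e_m(T^*)\le C\log m\;e_{n(m)}(T).$$
This proves part 3. Moreover, $\log n(m)/\log m\to1$, and $n(m)$ takes every sufficiently large integer value. So both limits in part 4 are at least as large for $T^*$ as for $T$. The reverse inequalities follow by symmetry. ∎

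## 4. K-convex spaces: proof of Theorem 5

We use three known results.

**(a) Reduction lemma** ([AMS], as stated in [Mi, Section 2]). Fix one of the bodies $K,L$, and let $a,b\ge1$. Suppose that $\log N(K,L)\le b\log N(L^\circ,a^{-1}K^\circ)$ for every choice of the other body with $K\subset4L$. Then, for every choice of the other body,
$$\log N(K,L)\le b\log_2(48a)\,\log N(L^\circ,(8a)^{-1}K^\circ).$$

**(b) Duality of convexified packing** (a consequence of [AMST, Theorem 2]). A convexly $t$-separated sequence in $K$, for the norm $\|\cdot\|_L$, has length at most $N(L^\circ,\tfrac t5K^\circ)^2$.

**(c) Elton's theorem** [El]. For each $\delta>0$ there is $c_\delta>0$ with the following property. Suppose $x_1,\dots,x_v$ lie in the unit ball of a real normed space and $\mathbb E\|\sum\epsilon_ix_i\|\ge\delta v$, where the $\epsilon_i$ are independent random signs. Then some subfamily of at least $c_\delta v$ vectors satisfies $\|\sum t_ix_i\|\ge c_\delta\sum|t_i|$ for all real coefficients.

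By (a), applied with the body that attains $\kappa$ fixed, it suffices to treat the case $K\subset4L$ with both losses $C\kappa^2$. We may assume $K\not\subset L$.

The K-convexity constant of $\ell_1^N$ is at least $c\sqrt{\log N}$. This is seen by applying the Rademacher projection to $\omega\mapsto\delta_\omega\in\ell_1(\{\pm1\}^k)$. Apply (c), with $\delta=1/160$, in the space that attains $\kappa$. We obtain an integer $2\le v\le e^{C\kappa^2}$ such that
$$\mathbb E\Big\|\frac1v\sum_{i=1}^v\epsilon_ix_i\Big\|_L\le\frac1{40}\qquad(x_1,\dots,x_v\in K).\tag{10}$$

Put $a=\lceil\log_2v\rceil$, $\|\cdot\|=20a\|\cdot\|_L$ and $R=160a$. Let $M$ be the maximal length of a convexly $1$-separated sequence in $K$ for this norm. Since $K$ contains a segment of length greater than $40a$, we have $M\ge20a$. Hence $H=\log(2RM)\le3\log M$.

Let $x$ be uniform on a maximal $20a$-separated subset of $K$. Apply Proposition 7 with $b=a$. Given $(x,s)$, draw $v$ independent copies $w_1,\dots,w_v$ of $w$. Then
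$$I(x;s,w_1,\dots,w_v)\le I(x;s)+v\,I(x;w\mid s)\le(a+2)H.$$
By symmetrization and (10),
$$\mathbb E\Big\|x-\frac1v\sum_iw_i\Big\|\le(2a+2)+a\le5a.$$
Now (7) and (b) give
$$\log N(K,L)\le Ca\log M\le2Ca\log N\big(L^\circ,(100a)^{-1}K^\circ\big).$$
Since $a\le C\kappa^2$, the theorem follows. ∎

## 5. Lower bounds

### 5.1. The finite-field metrics

The construction in this subsection is from [OAI]. We include the proof of what we need.

Fix integers $h\ge2$ and $r\ge1$, and put
$$D=\binom{r+h-1}{h},\qquad D'=\binom{r+h-2}{h-1},\qquad u=2h^2D.$$
Note that $D'\le D\le r^h$ and $D/D'\ge r/h$. Let $p>h^2u^{2h}$ be prime. Let $X$ be the space of symmetric $h$-linear forms on $\mathbb F_p^r$, so that $|X|=p^D$. Let $\mathcal E$ be the family of sets $E\subset[u]=\{1,\dots,u\}$ with $|E|\le u/h$.

Choose $t_1,\dots,t_u\in\mathbb F_p^r$ independently and uniformly. A fixed nonzero form vanishes on a fixed $h$-tuple with distinct indices with probability at most $h/p$. So the probability that some nonzero form vanishes on $2D$ such tuples, with pairwise disjoint index sets, is at most
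$$p^Du^{2hD}(h/p)^{2D}<1.$$
Fix vectors for which this does not happen. For $x\ne0$, let $E$ be the union of a maximal disjoint family of index sets on which $x$ vanishes. Then $E\in\mathcal E$, and
$$x(t_{i_1},\dots,t_{i_h})\ne0\quad\text{for all distinct }i_1,\dots,i_h\notin E.\tag{11}$$

Put $V_i=\{x\in X:x(t_i,\cdot,\dots,\cdot)=0\}$ and $V_S=\sum_{i\in S}V_i$, with $V_\varnothing=\{0\}$. For $E\in\mathcal E$, define
$$d_E(x,y)=\min\Big(\{h\}\cup\{|S|:\ S\subset[u]\setminus E,\ x-y\in V_S\}\Big).$$
These are translation-invariant metrics, and they have the following properties.

* **(P1)** Each $V_i$ has at most $p^{D'}$ cosets. If $i\notin E$ and $x-y\in V_i$, then $d_E(x,y)\le1$.
* **(P2)** If $x\ne y$, then $d_E(x,y)=h$ for some $E\in\mathcal E$.

For (P1), note that $V_i$ is the kernel of a linear map into the symmetric $(h-1)$-linear forms. For (P2), take $E$ as in (11) for the form $x-y$. Suppose $x-y\in V_S$ with $|S|<h$ and $S\cap E=\varnothing$. Extend $S$ to $h$ distinct indices outside $E$. By symmetry, every form in $V_S$ vanishes on the resulting tuple, which contradicts (11).

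### 5.2. Proof of Theorem 4(ii)

For the lower bound, divide the norm by $\varepsilon$. Let $M$ be the maximal length of a convexly $1$-separated sequence for the new norm. Let $a$ be the largest integer with $20a<1/\varepsilon$, and take $R=\lceil2/\varepsilon\rceil$ and $b=\lceil a(R^2H)^{1/a}\rceil$. Part (i) gives
$$\log N=O_\varepsilon\big((\log(2RM))^{1+1/a}\big).$$
Hence $\beta(\varepsilon)\ge1-\frac1{a+1}\ge1-20\varepsilon$.

For the upper bound, take $h=\lceil2/\varepsilon\rceil\le3/\varepsilon$ and a prime $p$ between $h^2u^{2h}$ and twice that number. Embed $X$ in $\ell_\infty(\mathcal E\times X)$ by
$$\Phi(x)=\big(d_E(x,y)/h\big)_{E,y}.$$
By (P2), all pairwise distances equal $1$.

Consider a sequence in $X$. Suppose that a term $x$ has, for every $i\in[u]$, a predecessor $x^{(i)}\in x+V_i$. By (P1) and $|E|\le u/h$,
$$\Big\|\Phi(x)-\frac1u\sum_i\Phi(x^{(i)})\Big\|_\infty\le\frac1h+\frac1h\le\varepsilon.$$
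So each term of a convexly $\varepsilon$-separated sequence lies in a coset of some $V_i$ that contains no earlier term. Its length $M$ is therefore at most $up^{D'}$.

As $r\to\infty$, we have $\log M=O_h(r^{h-1}\log r)$, while $\log|X|\ge r^h/h!$. Thus $\beta(\varepsilon)\le1-1/h\le1-\varepsilon/3$. ∎

### 5.3. Proof of Theorem 3

The logarithmic profile, the common index $i$ and the greedy choice of centres below follow [OAI]. The encoding there has a cost exponential in $u$. Step 2 replaces it by a cost polynomial in $u$, which is what gives a power gap.

Put
$$m=20a,\qquad h=2^m,\qquad k=m^2+1,\qquad r=32khb.$$
Let $D,D',u$ be as in Section 5.1, and put $W=2m^2k^2u^{h+1}$. Let $p\ge2^W$ be a prime, to be chosen in Step 3. In particular $p>h^2u^{2h}$. Define
$$\psi(t)=\frac1m\log_2\min\big(h,\max(1,t)\big)\in[0,1],$$
and
$$T:\ell_1(\mathcal E\times X)\to\ell_\infty(X),\qquad(T\lambda)(x)=\sum_{E,y}\lambda(E,y)\,\psi(d_E(x,y)).$$
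By (P2), the vectors $T^*\delta_x$ are at mutual distance $1$. Hence
$$e_{bn}(T^*)\ge\tfrac12\qquad\text{if }p^D\ge2^{bn}.\tag{12}$$

**Step 1: clustering.** Let $\lambda$ be a probability measure on $\mathcal E\times X$. By averaging, there is $i\in[u]$ with
$$\lambda\{(E,y):i\in E\}\le1/h\le1/m.$$

For $\ell=0,\dots,m-1$ in turn, do the following. As long as there is $z\in X$ such that the unassigned pairs $(E,y)$ with $d_E(z,y)\le2^\ell$ have mass at least $m^{-2}$, make these pairs a cluster of level $\ell$ with centre $z$. The pairs left at the end form one cluster of level $m$ with centre $0$. There are at most $k$ clusters. Replace each centre $z$ by the representative $z'$ of $z+V_i$, taken from a system of coset representatives fixed in advance.

Fix $x\in X$. Call a pair $(E,y)$ *bad* if $i\in E$, or if it has level $\ell\ge1$ and $d_E(x,y)\le2^{\ell-1}$. By the stopping rule at stage $\ell-1$, pairs of the second kind have mass less than $m^{-2}$ for each $\ell$. So the bad pairs have mass at most $2/m$.

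Consider any other pair, with level $\ell$ and new centre $z'$, and put $A=\max(1,d_E(x,y))$. Then $2^\ell\le2A$, and $d_E(y,z')\le2^{\ell+1}$ by (P1). The triangle inequality gives
$$A\le2^{\ell+1}+d_E(x,z')\le9A.$$
So replacing $\psi(d_E(x,y))$ by $\psi(2^{\ell+1}+d_E(x,z'))$ changes it by at most $4/m$. Summing over the clusters $\Gamma$, we obtain
$$\Big\|T\lambda-\sum_\Gamma G_\Gamma(\cdot-z'_\Gamma)\Big\|_\infty\le\frac6m,\qquad G_\Gamma(v)=\sum_{(E,y)\in\Gamma}\lambda(E,y)\,\psi\big(2^{\ell(\Gamma)+1}+d_E(v,0)\big).\tag{13}$$

**Step 2: counting.** Each $G_\Gamma$ lies in the convex hull of $0$ and the functions $\psi(2^{\ell+1}+d_E(\cdot,0))$. There are at most $1+(m+1)2^u\le4^u$ of these generators, and they take values in $[0,1]$.

All the generators depend on $v$ only through the family $\{S\subset[u]:|S|<h,\ v\in V_S\}$. There are at most $2^{u^h}$ such families. By random sampling, Hoeffding's inequality and a union bound over these families, each element of the convex hull is uniformly within $1/(mk)$ of an average of $m^2k^2u^h$ generators. The number of such averages is at most $2^W\le p$.

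An approximation to $T\lambda$ is thus specified by the index $i$ and, for each of $k$ possibly empty clusters, a coset of $V_i$ and one such average. By (13), a list of at most
$$u\,(p^{D'}\cdot p)^k\le p^{3kD'}$$
functions approximates $T\lambda$ within $7/m$ for every probability measure $\lambda$.

A general vector in the unit ball of $\ell_1$ has the form $\alpha\lambda-\alpha'\lambda'$, where $\lambda,\lambda'$ are probability measures, $\alpha,\alpha'\ge0$ and $\alpha+\alpha'\le1$. Round $\alpha$ and $\alpha'$ down to multiples of $1/m$. This gives a $9/m$-net of size at most $(m+1)^2p^{6kD'}\le p^{8kD'}$. Hence
$$e_n(T)\le\frac9m\qquad\text{if }p^{8kD'}\le2^{n-1}.\tag{14}$$

**Step 3: the prime.** Suppose $n\ge16kD'(W+2)$. Put $t=\lfloor n/(16kD')\rfloor$, and choose a prime $p$ with $2^{t-1}<p<2^t$. Then $p\ge2^W$ and $p^{8kD'}\le2^{n/2}\le2^{n-1}$. Also
$$D\log_2p\ge\frac{Dn}{32kD'}\ge\frac{rn}{32kh}=bn.$$
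By (12) and (14),
$$e_{bn}(T^*)\ge\frac12>\frac9{20}\ge a\,e_n(T).$$
Finally,
$$16kD'(W+2)\le r^{O(h^2)}\le(2b)^{O(m4^m)}\le(2b)^{\exp(Ca)}.$$
So the assumption on $n$ follows from the hypothesis of the theorem. ∎
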